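# Maximal totally real embeddings of arbitrary radius in $\mathbb C^3$

Claude

*Autonomous unpublished manuscript*

**Abstract**

A closed real analytic Riemannian manifold has a canonical maximal totally real embedding, whose complex structure was expanded along the zero section by Pali and Salvy. We ask how far from the zero section this structure can be induced by a totally real embedding in Euclidean space. For the round three-sphere this is the question left open by Morimoto and Nagano in their 1963 classification of homogeneous real hypersurfaces. A positive answer was known for small radii. We prove that every Grauert tube of finite radius over $S^3$, or over any homogeneous quotient of $S^3$, is biholomorphic to a domain in $\mathbb C^3$. This completes the classification of Morimoto and Nagano. The proof gives an embedding theorem for a class of affine line bundles in every dimension at least three. We also show that maps of Ahern–Rudin type, on which the earlier results were based, cannot reach large radii.

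## 1 Introduction and statement of the main result

**Terminology used in the main theorem.**

Let $M$ be a closed real analytic Riemannian manifold of dimension $n$. Near the zero section of $T_M$ there is a unique complex structure for which the curves $t+is\mapsto s\dot\gamma(t)$ are holomorphic for all geodesics $\gamma$. It is called the adapted complex structure, and it makes $M$ a maximal totally real submanifold. It is due to Guillemin–Stenzel [Gu-St], Lempert–Szőke [Le-Sz] and Szőke [Szo]. Its fiberwise Taylor series is computed in [Pali] and [Pal-Sal].

When the structure exists on $T^r_M:=\{\eta\in T_M:|\eta|<r\}$, this complex manifold is the *Grauert tube* of radius $r$. For the manifolds considered below it exists on all of $T_M$.

**Definition 1.1.** *A totally real embedding $M\to\mathbb C^n$ has radius at least $r$ if it extends to an injective holomorphic map $T^r_M\to\mathbb C^n$. A complex manifold of dimension $n$ is Euclidean on compact sets if each of its compact subsets has a neighborhood biholomorphic to an open subset of $\mathbb C^n$.*

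Every real analytic totally real embedding has some positive radius. The existence of such embeddings is a topological question, by the h-principle of Gromov [Gro]. For instance, every closed orientable three-manifold has one in $\mathbb C^3$ [Fo1]. These methods give no control on the radius.

**Notation 1.2.** *For $t>1$ we set*

$$Q^n:=\{w\in\mathbb C^{n+1}:w_1^2+\dots+w_{n+1}^2=1\},\qquad M^n_t:=\{w\in Q^n:|w|^2=t\}.$$

*The map $(p,\eta)\mapsto p\cosh|\eta|+i\eta\,|\eta|^{-1}\sinh|\eta|$ identifies the adapted complex structure of the round sphere with that of $Q^n$. The boundary of $T^r_{S^n}$ becomes $M^n_t$, with $t=\cosh 2r$. By a linear change of coordinates we identify the pair $(Q^3,S^3)$ with $(\mathrm{SL}_2(\mathbb C),\mathrm{SU}(2))$. The rows of a matrix in $\mathrm{SL}_2(\mathbb C)$ are written $(a,b)$ and $(c,d)$.*

The group $\mathrm{SO}(n+1)$ acts transitively on $M^n_t$. The radius of totally real embeddings of spheres therefore enters the classification of homogeneous hypersurfaces.

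**Theorem 1.3** ([Mo-Na], [Is1]). *Let $\Sigma\subset\mathbb C^n$, $n\geqslant2$, be a compact, simply connected, real analytic hypersurface on which a Lie group of CR transformations acts transitively. Then either $\Sigma$ is CR equivalent to $S^{2n-1}$, or $n=3$ and $\Sigma$ is CR equivalent to $M^3_t$ for some $t>1$.*

Morimoto and Nagano [Mo-Na] proved this with the two possibilities $n=3$ and $n=7$. They did not decide which $M^n_t$ actually occur in $\mathbb C^n$. Isaev [Is1] excluded $n=7$. Starting from the explicit totally real sphere of Ahern and Rudin [Ah-Ru], he also embedded $M^3_t$ in $\mathbb C^3$ for $t$ close to $1$. In [Is2] he obtained immersions for all $t$, and embeddings for $t<\sqrt5/2$. This corresponds to radii up to about $0.24$, and it is the best earlier result known to us. We remove the restriction on $t$.

**Theorem 1.4.** (***Main theorem: totally real embeddings of arbitrary radius***)
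*Let $\Gamma\subset\mathrm{SU}(2)$ be a finite subgroup, let $M=S^3/\Gamma$ carry the round metric, and let $0<r<\infty$. Then $T^r_M$ is biholomorphic to a domain in $\mathbb C^3$. The biholomorphism can be taken to be the restriction of a regular map $\mathrm{SL}_2(\mathbb C)/\Gamma\to\mathbb C^3$.*

*In particular, for every $t>1$ some polynomial map $\mathbb C^4\to\mathbb C^3$ restricts to a CR embedding of $M^3_t$. Thus every hypersurface listed in theorem 1.3 occurs.*

Up to diffeomorphism, the closed connected three-manifolds with a transitive action of a compact Lie group are

$$S^3/\Gamma,\qquad (S^1)^3,\qquad S^2\times S^1,\qquad (S^2\times S^1)/\{\pm1\},\qquad \mathbb{RP}^2\times S^1 .\tag{1.1}$$

**Corollary 1.5.** *(a) Give a manifold $M$ of the list (1.1) its standard metric. If $M$ has a totally real embedding in $\mathbb C^3$, then it has such embeddings of arbitrarily large radius. This is the case for all of them except $\mathbb{RP}^2\times S^1$.*

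*(b) A closed simply connected Riemannian $n$-manifold with totally real embeddings of arbitrarily large radius in $\mathbb C^n$ exists if and only if $n=3$ or $n\geqslant5$.*

We deduce the main theorem from a statement valid in all dimensions $n\geqslant 3$. We write the points of $\mathbb C^n$ as $(z,\zeta)\in\mathbb C\times\mathbb C^{n-1}$.

**Theorem 1.6.** *Let $n\geqslant3$ and let $P$ and $x$ be polynomials on $\mathbb C^n$. Set*

$$S:=\{P=0\},\qquad S^*:=S\smallsetminus\{z=x=0\},$$

*and assume that $d_\zeta P$ has no zeros on $S^*$. Let $X\to S^*$ be an algebraic principal $(\mathbb C,+)$-bundle whose total space is affine. Then each compact subset of $X$ has a neighborhood which admits an injective holomorphic map to $\mathbb C^n$ with first component $z$. In particular $X$ is Euclidean on compact sets.*

The image of a tube over $S^3$ is never a Runge domain. Indeed, the invariant holomorphic volume form of $\mathrm{SL}_2(\mathbb C)$ has nonzero integral over $S^3$, whereas every entire $3$-form is exact. So the approximation theory of Andersén–Lempert [An-Le] and Forstnerič–Rosay [Fo-Ro] does not apply to the tube as a whole.

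We apply it instead to the part of the tube over a small annulus $|z|\approx\delta$. There, an embedding defined near $z=0$ is approximated by embeddings defined away from $z=0$. The two pieces are then glued by Forstnerič's splitting theorem [Fo2] without changing $z$, so injectivity can be checked one fiber at a time.

The scheme of approximating and then splitting comes from [Fo2]. Approximation by automorphisms with parameters is due to Kutzschebauch [Kut], and thin Runge tubes around submanifolds were used by Forstnerič–Wold [Fo-Wo]. The new ingredient is the isotopy through graphs with poles in section 2.2. Section 4.1 gives a short direct proof for $S^3$, which may be read immediately after section 2.1.

Our result concerns finite radii. We do not know whether $\mathrm{SL}_2(\mathbb C)$ itself is biholomorphic to a domain in $\mathbb C^3$, and we obtain no bound for the degree of the polynomial maps.

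## 2 Proof of theorem 1.6

We set $W:=\mathbb C^*\times\mathbb C^{n-1}$. A compact subset of a complex manifold $Y$ is called $\mathcal O(Y)$-convex if it equals its holomorphic hull in $Y$. By Cartan's extension theorem, a compact subset of a closed submanifold $Z$ of a Stein manifold $Y$ is $\mathcal O(Y)$-convex if and only if it is $\mathcal O(Z)$-convex.

### 2.1 Convexity, approximation and gluing

**Lemma 2.1.** *Let $V$ be an open subset of a Stein manifold $Y$ and let $T$ be a compact metric space. Let $\mathcal E\subset T\times V$ be a compact set whose slices $E_t\subset V$ are $\mathcal O(V)$-convex. Then the set of $t$ for which $E_t$ is $\mathcal O(Y)$-convex is open in $T$.*

**Proof.** If $E_{t_0}$ is $\mathcal O(Y)$-convex, it has a compact $\mathcal O(Y)$-convex neighborhood $N\subset V$. For $t$ near $t_0$ we have $E_t\subset N$, so the hull of $E_t$ in $Y$ lies in $N$. Each point of $N\smallsetminus E_t$ is separated from $E_t$ by a function in $\mathcal O(V)$. By the Oka–Weil theorem, this function is a uniform limit on $N$ of functions in $\mathcal O(Y)$. □

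The next lemma is the Andersén–Lempert–Forstnerič–Rosay theorem with a parameter in $\mathbb C^*$; compare [Kut]. A proof of this version is included in the appendix.

**Lemma 2.2.** *Let $E$ be a compact subset of a complex manifold $X$ of dimension $n\geqslant3$. Let $(t,p)\mapsto\varphi_t(p)\in W$ be holomorphic near $[0,1]\times E$ in $\mathbb C\times X$, with first component independent of $t$. Assume that, for every $t\in[0,1]$, the map $\varphi_t$ is injective near $E$ and $\varphi_t(E)$ is $\mathcal O(W)$-convex. Then $\varphi_1$ is a uniform limit on $E$ of maps $\Psi\circ\varphi_0$, where $\Psi$ is an automorphism of $W$ preserving $z$.*

The conclusion is a transitive relation between $\varphi_0$ and $\varphi_1$. It therefore holds for a finite concatenation of such isotopies.

We use the following splitting theorem.

**Theorem 2.3** ([Fo2, Theorem 4.1]). *Let $A$ and $B$ be compact subsets of a complex manifold $X$. Assume that $A\cup B$ has a basis of Stein neighborhoods and that $\overline{A\smallsetminus B}\cap\overline{B\smallsetminus A}=\emptyset$. For every open set $\widetilde C\supset A\cap B$ there are neighborhoods $A'$, $B'$, $C'$ of $A$, $B$, $A\cap B$ with the following property. Every injective holomorphic map $\gamma:\widetilde C\to X$ sufficiently close to the identity satisfies $\gamma\circ\alpha=\beta$ on $C'$, where $\alpha:A'\to X$ and $\beta:B'\to X$ are injective holomorphic maps which tend to the identity as $\gamma$ does. If $\gamma$ preserves the plaques of a nonsingular holomorphic foliation of $X$, then $\alpha$ and $\beta$ can be chosen to do so.*

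**Lemma 2.4.** *Let $X$ be a Stein manifold of dimension $n$, let $z:X\to\mathbb C$ be a holomorphic submersion, and let $K\subset X$ be compact and $\mathcal O(X)$-convex. For some $\delta>0$ set*

$$K_{\rm in}:=K\cap\{|z|\leqslant3\delta\},\qquad K_{\rm out}:=K\cap\{|z|\geqslant2\delta\}.$$

*Let $G$ be an injective holomorphic map from a neighborhood of $K_{\rm in}$ to $\mathbb C^n$. Let $H_j$ be injective holomorphic maps from a fixed neighborhood of $K_{\rm out}$ to $\mathbb C^n$. Assume that all these maps have first component $z$, and that $H_j\to G$ uniformly on a neighborhood of $K_{\rm in}\cap K_{\rm out}$. Then a neighborhood of $K$ admits an injective holomorphic map to $\mathbb C^n$ with first component $z$.*

**Proof.** Let $\widetilde C$ be a smaller, relatively compact neighborhood of $K_{\rm in}\cap K_{\rm out}$. For large $j$ the maps $\gamma_j:=G^{-1}\circ H_j$ are defined and injective on $\widetilde C$. They preserve $z$ and tend to the identity.

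Apply theorem 2.3 with $A=K_{\rm out}$, $B=K_{\rm in}$ and the foliation by the level sets of $z$. For large $j$ we obtain maps $\alpha$ and $\beta$, close to the identity and preserving $z$, such that

$$H_j\circ\alpha=G\circ\beta\quad\text{near }K_{\rm in}\cap K_{\rm out}.$$

The two sides define a local biholomorphism $F$ near $K$, with first component $z$.

Two points of $K$ with the same image have the same value of $z$. Hence they both lie in $K_{\rm out}$, where $H_j\circ\alpha$ is injective, or both lie in $K_{\rm in}$, where $G\circ\beta$ is injective. So $F$ is injective on $K$. Being a local biholomorphism, it is injective near $K$. □

### 2.2 An isotopy through graphs with poles

Let $X$ be as in theorem 1.6. The assumption on $d_\zeta P$ shows that $S^*$ is smooth and that $z$ is a submersion on $S^*$, hence on $X$.

The smooth affine varieties $S_z:=S\cap\{z\ne0\}$ and $S_x:=S\cap\{x\ne0\}$ cover $S^*$. Let $S_{zx}$ be their intersection. The bundle is trivial over $S_z$ and over $S_x$. We write the corresponding open subsets of $X$ as

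$$X_z=S_z\times\mathbb C\ni(q,u),\qquad X_x=S_x\times\mathbb C\ni(q,v).$$

Over $S_{zx}$ we have

$$u=v+s(q),\qquad s=\frac{g}{z^mx^m},$$

for some polynomial $g$ and some integer $m\geqslant 1$.

Let $K\subset X$ be compact. After replacing it by its hull, we may assume that it is $\mathcal O(X)$-convex. The function $x$ has no zeros on $X\cap\{z=0\}$. So there are $\delta_0,R>0$ such that

$$K\cap\{|z|\leqslant\delta_0\}\subset\{(q,v)\in X_x:\ |\zeta|<R,\ |x|>1/R,\ |v|<R\}.\tag{2.1}$$

For $\delta\geqslant0$ and $0\leqslant\lambda\leqslant1$, consider the compact $\mathcal O(X_x)$-convex sets

$$B(\delta,\lambda):=\{(q,v)\in X_x:\ |z|\leqslant4\delta,\ |\zeta|\leqslant R,\ |x|\geqslant1/R,\ |v|\leqslant\lambda R\}.$$

The hypersurface $X\cap\{z=0\}$ is closed both in $X_x$ and in $X$. Hence all the sets $B(0,\lambda)$ are $\mathcal O(X)$-convex. By lemma 2.1 and the compactness of $[0,1]$, we can fix $0<\delta<\delta_0/3$ such that $B(\delta,\lambda)$ is $\mathcal O(X)$-convex for all $\lambda\in[0,1]$.

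We now define

$$A:=\{q\in S:\ \delta\leqslant|z|\leqslant4\delta,\ |\zeta|\leqslant R,\ |x|\geqslant1/R\}\subset S_{zx}.$$

For $f\in\mathcal O(S_{zx})$ and $0\leqslant\lambda\leqslant 1$, we set

$$E(\lambda,f):=\{(q,u)\in S_z\times\mathbb C:\ q\in A,\ |u-f(q)|\leqslant\lambda R\}.$$

These sets are compact and $\mathcal O(S_{zx}\times\mathbb C)$-convex. By (2.1), the set $E:=E(1,s)\subset X$ contains $K_{\rm in}\cap K_{\rm out}$ in its interior.

We will move $s$ to a function which is holomorphic across $z=0$. Set

$$f_\tau:=(1-\tau)s+\frac{\tau}{x^{m+1}},\qquad0\leqslant\tau\leqslant1 .$$

**Lemma 2.5.** *There is $\eta\in(0,1)$ such that the sets*

$$E(\lambda,s),\quad0\leqslant\lambda\leqslant1,\qquad\text{and}\qquad E(\eta,f_\tau),\quad0\leqslant\tau\leqslant1,\tag{2.2}$$

*are all $\mathcal O(S_z\times\mathbb C)$-convex.*

**Proof.** We have $E(\lambda,s)=B(\delta,\lambda)\cap\{|1/z|\leqslant1/\delta\}$. The choice of $\delta$ thus gives the assertion for the first family. In particular it holds for $E(0,f_0)$.

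For $\tau>0$, consider the closed subvariety of $S_z\times\mathbb C$ defined by

$$x^{m+1}u=\tau+(1-\tau)\,x\,g\,z^{-m}.$$

The function $x$ has no zeros on it. It is therefore exactly the graph of $f_\tau$ over $S_{zx}$. The set $E(0,f_\tau)$ is holomorphically convex in this closed submanifold, and so is $\mathcal O(S_z\times\mathbb C)$-convex.

Now apply lemma 2.1 to the family $E(\lambda,f_\tau)$, with $(\lambda,\tau)\in[0,1]^2$. The set of parameters giving convex sets is open and contains $\{0\}\times[0,1]$. Hence it contains $\{\eta\}\times[0,1]$ for small $\eta>0$. □

### 2.3 Thin tubes around the hypersurface

By the Nullstellensatz there are regular maps $\nu_0:S_z\to\{0\}\times\mathbb C^{n-1}$ and $\nu_1:S_x\to\{0\}\times\mathbb C^{n-1}$ with $dP(\nu_0)=1$ and $dP(\nu_1)=1$. On $S_{zx}$ we set $\nu_\sigma:=(1-\sigma)\nu_0+\sigma\nu_1$, and we define

$$J_{\varepsilon,\sigma}(q,u):=q+\varepsilon u\,\nu_\sigma(q)\in\mathbb C^n.$$

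These maps preserve $z$. The map $J_{\varepsilon,0}$ is defined on $S_z\times\mathbb C$, and $J_{\varepsilon,1}$ is defined on $S_x\times\mathbb C$. The fields $\nu_0$ and $\nu_1$ are transverse to $S$. So each of these two maps is injective on any given relatively compact subset of its domain, once $\varepsilon>0$ is small.

**Lemma 2.6.** *For all sufficiently small $\varepsilon>0$, all $\sigma\in[0,1]$ and all sets $E'$ in (2.2), the map $J_{\varepsilon,\sigma}$ is injective near $E'$ and $J_{\varepsilon,\sigma}(E')$ is $\mathcal O(W)$-convex.*

**Proof.** Consider the Stein manifold

$$Y:=\{(\varepsilon,\sigma,p,w)\in\mathbb C^2\times W\times\mathbb C:\ P(p)=\varepsilon w\}.$$

It is smooth because $dP\neq0$ on $S_z$. For the same reason, $\varepsilon$ is a submersion along $\{\varepsilon=0\}$. The fiber of $Y$ over $(\varepsilon,\sigma)$ is $S_z\times\mathbb C$ if $\varepsilon=0$. If $\varepsilon\neq0$, it is identified with $W$ by the coordinate $p$.

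We have $P(J_{\varepsilon,\sigma}(q,u))=\varepsilon u+O(\varepsilon^2)$. Hence

$$\Theta(\varepsilon,\sigma,q,u):=\big(\varepsilon,\ \sigma,\ J_{\varepsilon,\sigma}(q,u),\ \varepsilon^{-1}P(J_{\varepsilon,\sigma}(q,u))\big)$$

extends to a holomorphic map $\mathbb C^2\times S_{zx}\times\mathbb C\to Y$. This map preserves $\varepsilon$ and is the identity on $\{\varepsilon=0\}$.

Let $L$ be the union of the sets (2.2), which is compact. Then $\Theta$ maps a neighborhood of $\{0\}\times[0,1]\times L$ biholomorphically onto an open set $V\subset Y$. This gives the injectivity.

For $\varepsilon$ in a small interval $[0,\varepsilon_0]$, the sets $\Theta(\{(\varepsilon,\sigma)\}\times E')$ form a compact family of $\mathcal O(V)$-convex sets. When $\varepsilon=0$ they are $\mathcal O(Y)$-convex, by lemma 2.5. By lemma 2.1 they remain $\mathcal O(Y)$-convex for all small $\varepsilon$, uniformly in $\sigma$ and $E'$. Restricting to the fiber over $(\varepsilon,\sigma)$ gives the conclusion. □

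### 2.4 End of the proof

Define maps to $\mathbb C^n$ by

$$H(q,u):=J_{\varepsilon,0}(q,u)\quad\text{on }X_z,\qquad G(q,v):=J_{\varepsilon,1}\big(q,\ \eta v+x^{-m-1}\big)\quad\text{on }X_x .$$

We fix $\varepsilon>0$ so small that lemma 2.6 holds, that $H$ is injective near $K_{\rm out}$, and that $G$ is injective near $K_{\rm in}$.

Near $E$, in the coordinates $(q,v)$, the following three isotopies lead from $H$ to $G$:

$$\begin{aligned}
(q,v)&\longmapsto J_{\varepsilon,0}\big(q,\ \lambda v+s(q)\big),&&\lambda\text{ from }1\text{ to }\eta,\\
(q,v)&\longmapsto J_{\varepsilon,0}\big(q,\ \eta v+f_\tau(q)\big),&&\tau\text{ from }0\text{ to }1,\\
(q,v)&\longmapsto J_{\varepsilon,\sigma}\big(q,\ \eta v+f_1(q)\big),&&\sigma\text{ from }0\text{ to }1 .
\end{aligned}$$

Each is holomorphic in its parameter and preserves $z$. By lemma 2.6, all these maps are injective near $E$, and they send $E$ to $\mathcal O(W)$-convex sets.

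Lemma 2.2 gives automorphisms $\Psi_j$ of $W$, preserving $z$, such that $\Psi_j\circ H\to G$ uniformly on $E$. The maps $H_j:=\Psi_j\circ H$ are injective on a fixed neighborhood of $K_{\rm out}$, and $E$ is a neighborhood of $K_{\rm in}\cap K_{\rm out}$. Theorem 1.6 now follows from lemma 2.4. □

## 3 Proof of the main theorem and of its corollary

### 3.1 Homogeneous spherical space forms

The group $\Gamma$ acts on $\mathrm{SL}_2(\mathbb C)$ by right multiplication. This action is the holomorphic extension of its isometric action on $S^3$. Hence $T_M$, with its adapted complex structure, is the smooth affine variety $X:=\mathrm{SL}_2(\mathbb C)/\Gamma$.

The first row defines a $\Gamma$-equivariant principal $\mathbb C$-bundle $\mathrm{SL}_2(\mathbb C)\to\mathbb C^2\smallsetminus\{0\}$. Here $\mathbb C$ acts by adding multiples of the first row to the second. The group $\Gamma$ acts freely on the base. Over each invariant affine open set, we obtain an equivariant section by averaging. Therefore

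$$X\longrightarrow(\mathbb C^2\smallsetminus\{0\})/\Gamma$$

is an algebraic principal $\mathbb C$-bundle.

By Klein's theorem (see [Slo]), $\mathbb C^2/\Gamma$ is a surface $S=\{P=0\}\subset\mathbb C^3$, with $0$ mapped to $0$. The polynomial $P$ is given by the following table.

| $\Gamma$ | $P(z,\zeta_1,\zeta_2)$ |
|---|---|
| cyclic of order $p\geqslant1$ | $\zeta_1^2+\zeta_2^2+z^p$ |
| binary dihedral of order $4k$, $k\geqslant2$ | $\zeta_1^2+\zeta_2^{k+1}+\zeta_2z^2$ |
| binary tetrahedral | $\zeta_1^2+\zeta_2^3+z^4$ |
| binary octahedral | $\zeta_1^2+\zeta_2^3+\zeta_2z^3$ |
| binary icosahedral | $\zeta_1^2+\zeta_2^3+z^5$ |

Take $x:=\zeta_1$. In every row, the equations $P=z=x=0$ define the origin. So $S^*=S\smallsetminus\{0\}$.

The equations $P=d_\zeta P=0$ have no nonzero solution. This is immediate in the first, third and fifth rows. In the other two rows, $P=\zeta_1^2+\zeta_2(\zeta_2^k+z^l)$ for some $k$ and $l$, and the equations read

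$$\zeta_1=0,\qquad \zeta_2(\zeta_2^k+z^l)=0,\qquad (k+1)\zeta_2^k+z^l=0 .$$

They force $\zeta_2=z=0$.

So theorem 1.6 applies to $X$. Let $K$ be a compact $\mathcal O(X)$-convex neighborhood of the closure of $T^r_M$, and let $F$ be an injective holomorphic map from a neighborhood of $K$ to $\mathbb C^3$. By the Oka–Weil theorem, $F$ is a uniform limit on $K$ of regular maps $X\to\mathbb C^3$. A sufficiently good approximation is injective near the closure of $T^r_M$.

For $\Gamma=\{1\}$, this regular map is the restriction of a polynomial map on $\mathbb C^4$. It sends $M^3_t$, $t=\cosh2r$, onto a CR equivalent real analytic hypersurface of $\mathbb C^3$. That hypersurface is compact, homogeneous and diffeomorphic to $S^2\times S^3$. This proves theorem 1.4. □

### 3.2 Proof of corollary 1.5

The adapted complex structure is compatible with Riemannian products and coverings, and $Q^1\simeq\mathbb C^*$. We also note that $\mathbb C\times Q^k$ is Euclidean on compact sets. Indeed, the map $(w,q)\mapsto(1+\varepsilon w)q$ is injective on $\{|w|<1/\varepsilon\}\times Q^k$.

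(a) The spaces $S^3/\Gamma$ are covered by theorem 1.4. The tangent bundles of the next three manifolds in (1.1) are

$$(\mathbb C^*)^3\subset\mathbb C^3,\qquad Q^2\times\mathbb C^*\subset Q^2\times\mathbb C,\qquad (Q^2\times\mathbb C^*)/\{\pm1\}.$$

The last of these is mapped biholomorphically onto the complement of a quadratic cone in $\mathbb C^3$ by $(q,w)\mapsto wq$. So all three are Euclidean on compact sets.

A totally real embedding in $\mathbb C^3$ trivializes $\mathbb C\otimes T_M$. The first Chern class of this bundle reduces modulo $2$ to the square of the first Stiefel–Whitney class of $M$. This square is nonzero for $\mathbb{RP}^2\times S^1$.

(b) Compact subsets of $Q^3\times Q^k$ have neighborhoods which embed in $\mathbb C^3\times Q^k=\mathbb C^2\times(\mathbb C\times Q^k)$. So $Q^3\times Q^k$ is Euclidean on compact sets. Thus $S^3$ and $S^3\times S^k$, $k\geqslant2$, are the required examples.

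Conversely, the normal bundle of a totally real $n$-manifold in $\mathbb C^n$ is isomorphic to its tangent bundle. So a closed orientable one has Euler characteristic zero. This excludes simply connected manifolds of dimensions $2$ and $4$, and there is no closed simply connected manifold of dimension $1$. □

## 4 The case of the three-sphere

### 4.1 Alternative proof in the case $\Gamma=\{1\}$

For $X=\mathrm{SL}_2(\mathbb C)$, the construction can be written in terms of a single automorphism of $\mathbb C^2$. We take $z:=a$, which is a submersion on $X$. Let $K\subset X$ be a compact $\mathcal O(X)$-convex set on which all matrix entries have modulus less than some $R\geqslant1$.

On $\mathbb C^*\times\mathbb C$ consider the shears

$$\chi_t(b,c):=\Big(b,\ c+\frac tb+\frac t{b^2}\Big),\qquad0\leqslant t\leqslant1 .$$

They send the hyperbola $bc=-1$ to closed curves in $\mathbb C^2$. For $t>0$ the image is the curve $b^2c=(t-1)b+t$. Set

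$$N_\eta:=\Big\{(b,c):\ \frac1{8R}\leqslant|b|\leqslant R,\ \Big|c+\frac1b\Big|\leqslant\eta\Big\}.$$

The sets $\chi_t(N_0)$ are polynomially convex. By lemma 2.1, so are the sets $\chi_t(N_\eta)$, $0\leqslant t\leqslant1$, for some $\eta\in(0,1)$. By [Fo-Ro, Theorem 2.1], which is lemma 2.2 without the parameter $z$, there are automorphisms $\Psi^j=(\Psi^j_1,\Psi^j_2)$ of $\mathbb C^2$ converging to $\chi_1$ uniformly on $N_\eta$.

Let $\delta:=\eta/(32R^2)$ and $\mu:=a/\delta$. Define

$$G:=\Big(a,\ b,\ \frac{\delta d}{b}+\frac1{b^2}\Big)\quad\text{on }\{b\neq0\},$$

$$H_j:=\Big(a,\ \ \mu\,\Psi^j_1(b/\mu,\mu c),\ \ \mu^{-2}\,\Psi^j_2(b/\mu,\mu c)\Big)\quad\text{on }\{a\neq0\}.$$

The functions $(a,b,d)$ are global coordinates on $\{b\neq0\}$, and $(a,b,c)$ are global coordinates on $\{a\neq0\}$. Hence $G$ and $H_j$ are injective.

Suppose that $|a|<4\delta$ and $|b|,|c|,|d|<R$. Then $|bc|=|ad-1|>1/2$, so $|b|>1/(2R)$. In particular $G$ is defined near $K_{\rm in}$. If moreover $|a|>\delta$, then

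$$\frac1{8R}\leqslant\Big|\frac b\mu\Big|\leqslant R,\qquad\Big|\mu c+\frac\mu b\Big|=\Big|\frac{\mu ad}{b}\Big|\leqslant32\,\delta R^2=\eta .$$

So $(b/\mu,\mu c)\in N_\eta$. On this neighborhood of $K_{\rm in}\cap K_{\rm out}$, the maps $H_j$ therefore converge uniformly to

$$\Big(a,\ b,\ \frac{bc+1}{\mu b}+\frac1{b^2}\Big)=G,$$

where we used $bc+1=ad$. Lemma 2.4 gives an injective holomorphic map from a neighborhood of $K$ to $\mathbb C^3$. □

### 4.2 Maps of Ahern–Rudin type have bounded radius

The totally real spheres used in [Ah-Ru], [Is1] and [Is2] are graphs over the unit sphere of $\mathbb C^2$. Their holomorphic extensions have the form $(a,b,f)$. Such maps preserve a fibration with fibers of dimension one, whereas our construction uses fibers of dimension two. This difference is essential.

**Proposition 4.1.** *There is $r_0$ such that, for $r>r_0$, no holomorphic map $(a,b,f):T^r_{S^3}\to\mathbb C^3$ is injective.*

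**Proof.** The vector field $L:=a\,\partial_c+b\,\partial_d$ is complete on $\mathrm{SL}_2(\mathbb C)$. Its orbits are the fibers of $(a,b)$. If $(a,b,f)$ is injective, then $Lf$ has no zeros. Since the tube is simply connected, we can write $Lf=e^h$ with $h$ holomorphic.

The orbit of each point of $T^1_{S^3}$ stays in $T^r_{S^3}$ for complex times of modulus less than $\varrho(r)$, where $\varrho(r)\to\infty$ as $r\to\infty$. The function $f$ is univalent on these discs. Bieberbach's inequality gives

$$|Lh|=\Big|\frac{L^2f}{Lf}\Big|\leqslant\frac4{\varrho(r)}\qquad\text{on }T^1_{S^3}.$$

By the Cauchy estimates, the norm of $Lh$ in the Sobolev space $H^2(\mathrm{SU}(2))$ is $O(1/\varrho(r))$.

On $\mathrm{SU}(2)$, the operator $L$ is the right invariant complex vector field defined by an elementary nilpotent matrix. It commutes with the Laplacian. In the irreducible representation of dimension $l+1$, its nonzero singular values are $\sqrt{k(l+1-k)}\geqslant1$, for $1\leqslant k\leqslant l$.

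Let $h_0$ be the orthogonal projection of $h|_{\mathrm{SU}(2)}$ onto the kernel of $L$. It is a smooth function, and the Sobolev inequality gives

$$\sup_{\mathrm{SU}(2)}|h-h_0|\leqslant C\|h-h_0\|_{H^2}\leqslant C'\|Lh\|_{H^2}=O(1/\varrho(r)).$$

On the other hand, the invariance of the Haar probability measure gives

$$0=\int_{\mathrm{SU}(2)}L\big(e^{-h_0}f\big)=\int_{\mathrm{SU}(2)}e^{h-h_0}.$$

For large $r$ the last integral is close to $1$, a contradiction. □

## 5 Appendix

We prove lemma 2.2 by the method of [Fo-Ro]. We use the lemma of Andersén–Lempert [An-Le]; see also [Fo3, Chapter 4]. It states that every polynomial vector field on $\mathbb C^{k}$, $k\geqslant2$, is a finite sum of polynomial vector fields which are complete in complex time.

**Proof of lemma 2.2.** The map $(t,p)\mapsto(t,\varphi_t(p))$ is a biholomorphism near $[0,1]\times E$. Let $\Sigma\subset\mathbb C\times W$ be the image of $[0,1]\times E$.

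We first check that $\Sigma$ is $\mathcal O(\mathbb C\times W)$-convex. Let $(t_0,w)\notin\Sigma$. If $t_0\notin[0,1]$, a polynomial in $t$ separates this point from $\Sigma$. Otherwise, choose $f\in\mathcal O(W)$ with

$$|f(w)|>1>\sup_{\varphi_{t_0}(E)}|f| .$$

Then the function $(1-(t-t_0)^2)^Nf$ separates the point from $\Sigma$ when $N$ is large.

The velocity field $\xi_t:=(\partial_t\varphi_t)\circ\varphi_t^{-1}$ is holomorphic near $\Sigma$ and has no component along $z$. By the Oka–Weil theorem, it is a uniform limit on a fixed neighborhood of $\Sigma$ of fields which are polynomial in $t$, $z$, $z^{-1}$, $\zeta$ and have no component along $z$. Since $n-1\geqslant2$, each of these fields is a finite sum

$$\xi'_t=\sum_k a_k(t,z)\,V_k(\zeta),$$

where $a_k\in\mathbb C[t,z,z^{-1}]$ and the $V_k$ are complete polynomial vector fields on $\mathbb C^{n-1}$.

If $\xi'$ is close enough to $\xi$, Gronwall's inequality shows that the flow of $\xi'$ exists on $\varphi_0(E)$ up to time $1$. It also shows that the time-one map is as close to $\varphi_1\circ\varphi_0^{-1}$ as we wish.

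For fixed $t$, each field $a_k(t,z)V_k(\zeta)$ is complete on $W$, because $z$ is constant along it. Its flow consists of automorphisms of $W$ preserving $z$. Let $\Psi_{l,N}$ be the composition, over all $k$, of the time-$1/N$ maps of the fields $a_k(l/N,z)V_k$. On compact sets,

$$\Psi_{l,N}=\mathrm{id}+N^{-1}\xi'_{l/N}+O(N^{-2}),$$

uniformly for $0\leqslant l<N$. By the convergence of Euler's method, the automorphisms $\Psi_{N-1,N}\circ\dots\circ\Psi_{0,N}$ converge uniformly on $\varphi_0(E)$ to the time-one map of $\xi'$. □
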